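\documentclass{article}

\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cc}{\mathrm{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\divv}{div}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{setting}{Setting}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{A geometric characterization of sets with variational mean curvature in $L^p$, and the exact regularity class in Massari's theorem}
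\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We characterize the sets in $\R^n$ which have a variational mean curvature in $L^p$, $1<p<\infty$. The least $L^p$ norm of such a curvature is comparable with a multiscale distance of the set from half-spaces, and also with a distance from unions of balls. This holds if $n\le7$ or $p<8$, and the local form of the characterization fails in all other cases. In every dimension we deduce that $W^{2p/(p+1),\,p+1}$ is the exact regularity class in Massari's theorem, and we obtain a partial regularity theorem for all $p>1$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, for $n\ge2$ and $p\in(1,\infty)$, we determine which sets $E\subseteq\R^n$ minimize Massari's functional
\[
  \mathcal F_H^U(F):=P(F,U)-\int_{U\cap F}H\dd x
\]
for at least one function $H$ of class $L^p$. Here $P(F,U)$ is the perimeter of $F$ in the open set $U$.

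For $p=1$, every set of finite perimeter has this property \cite{BGT87}. For $p>n$, Massari's theorem \cite{Mas74,Mas75} asserts that the reduced boundary of such a set is of class $C^{1,\alpha}$, and Schmidt and Sch\"utt \cite{SS23,SS24} have shown that the best exponent is $\alpha=\frac{p-n}{p+1}$. (In \cite{SS24} the ambient dimension is called $n+1$.) This regularity is necessary but not sufficient, and for $p\le n$ it is not even necessary. We replace it with conditions which are necessary and sufficient, apply to arbitrary measurable sets, and cover all $p>1$. Our statements use the following notions.

\begin{defi}[variational mean curvatures]\label{DEF:vmc}
Let $U\subseteq\R^n$ be open. A function $H\in L^1_\loc(U)$ is a \textbf{variational mean curvature} of $E$ in $U$ if $E$ has locally finite perimeter in $U$ and $\mathcal F_H^W(E)\le\mathcal F_H^W(F)$ holds whenever $W$ is open and $E\sd F\Subset W\Subset U$.
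\end{defi}

\begin{defi}[distance from half-spaces and from unions of balls]
For measurable $E,A\subseteq\R^n$, $x\in\R^n$, and $r,\rho>0$, we set
\[
  \beta_E(x,r):=\inf_\Pi\frac{|(E\sd\Pi)\cap B_r(x)|}{r^n}\,,\qquad
  \delta_E(\rho,A):=\inf_G|(E\sd G)\cap A|+\inf_G|(E^\cc\sd G)\cap A|\,.
\]
Here $\Pi$ runs through all open half-spaces, including those which contain or miss $B_r(x)$, and $G$ runs through all unions of open balls of radius $\rho$, including the empty union.
\end{defi}

We compare the three quantities
\begin{gather*}
  \mathcal K_p(E):=\inf\bigg\{\int_{\R^n}|H|^p\dd x\,:\,H\text{ is a variational mean curvature of }E\text{ in }\R^n\bigg\}\,,\\
  \mathcal R_p(E):=\int_0^\infty\frac{\delta_E(\rho,\R^n)}{\rho^{p+1}}\dd\rho\,,\qquad\qquad
  \mathcal B_p(E):=\int_0^\infty\int_{\R^n}\bigg(\frac{\beta_E(x,r)}r\bigg)^{p+1}\dd x\dd r\,,
\end{gather*}
where $\inf\emptyset=\infty$. The main result is that they agree up to constants:

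\begin{theo}[characterization of sets with variational mean curvature in $L^p$]\label{THEO:main}
Let $n\ge2$ and $p\in(1,\infty)$. There is a constant $C=C(n,p)$ such that every measurable $E\subseteq\R^n$ of finite measure satisfies
\[
  \mathcal K_p(E)\le C\,\mathcal R_p(E)\qquad\text{and}\qquad\mathcal R_p(E)\le C\,\mathcal B_p(E)\,.
\]
If
\begin{equation}\label{EQ:dim}
  n\le7\qquad\text{or}\qquad p<8\,,
\end{equation}
then also
\[
  \mathcal B_p(E)\le C\,\mathcal K_p(E)\,.
\]
\end{theo}

The definitions of $\mathcal R_p$ and $\mathcal B_p$ involve only volumes. We assume no density bounds or topological conditions, and finiteness of the perimeter is part of the conclusion.

We know of no earlier necessary and sufficient geometric condition for any $p>1$. The closest general result is Barozzi's construction \cite{Bar94} of a variational mean curvature with least $L^p$ norm on $E$. That curvature is defined through a family of minimization problems, and its integrability cannot be read off from the shape of $E$. It is classical to bound it from above by means of balls contained in $E$; see \cite{GM94,IM21}. For a necessary condition the balls must be allowed to cross $\partial E$, since for $p<n$ the set $E$ may have a dense collection of small holes. In its form, Theorem \ref{THEO:main} belongs to the quantitative theory of rectifiability of Jones \cite{Jon90} and David and Semmes \cite{DS93}. Coefficients related to $\beta_E$ are used in \cite{FTV25}, and hypersurfaces with finite integral Menger curvature are described by fractional Sobolev spaces in \cite{BK12}.

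The theorem has a local counterpart, which also shows that \eqref{EQ:dim} is the right restriction:

\begin{theo}[local characterization]\label{THEO:local}
Let $n\ge2$ and $p\in(1,\infty)$. For open $U\subseteq\R^n$ and measurable $E\subseteq\R^n$, consider the following conditions, each required for all open $V\Subset U$:
\begin{enumerate}[label=\rm(\roman*)]
\item\label{IT:H} $E$ has a variational mean curvature $H\in L^p(V)$ in $V$,
\item\label{IT:R} $\displaystyle\int_0^1\delta_E(\rho,V)\,\rho^{-p-1}\dd\rho<\infty$,
\item\label{IT:B} $\displaystyle\int_0^1\int_V\beta_E(x,r)^{p+1}r^{-p-1}\dd x\dd r<\infty$.
\end{enumerate}
Then \ref{IT:B} implies \ref{IT:R}, and \ref{IT:R} implies \ref{IT:H}. The three conditions are equivalent if \eqref{EQ:dim} holds. They are also equivalent, for all $n$ and $p$, if $E$ has $C^1$ boundary in $U$. For all $n\ge8$ and $p\ge8$ there is a set which satisfies \ref{IT:H} in $U=\R^n$, but neither \ref{IT:R} nor \ref{IT:B}.
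\end{theo}

The counterexample is the Simons cone. For $n\ge8$ and $p\ge8$, a characterization near singular points would have to take minimal cones into account, and we do not obtain one.

We illustrate the theorems in three situations, to which we return in Section \ref{SUBSEC:models}:

\begin{enumerate}[label=(\Alph*)]
\item\label{IT:A} \textbf{\boldmath$C^{1,\alpha}$ domains:} For $\alpha\in(0,1)$, all bounded $C^{1,\alpha}$ domains have a variational mean curvature in $L^p$ if and only if $p<\frac{1+\alpha}{1-\alpha}$. Such domains are the subject of the recent preprint \cite{SS26}. Its full text was not available to us, and we claim no novelty for this special case.
\item\label{IT:Aff} \textbf{Affine images:} Under \eqref{EQ:dim}, the class of sets of finite measure with $\mathcal K_p(E)<\infty$ is invariant under all invertible affine maps, although these maps do not preserve minimality.
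\item\label{IT:TV} \textbf{The total variation:} In every dimension, and for $|E|<\infty$, the total variation has a subgradient in $L^2(\R^n)$ at $\one_E$ if and only if $\mathcal B_2(E)<\infty$. The existence of this subgradient is the source condition of total variation denoising; see \cite{CDPP17}.
\end{enumerate}

Our principal application concerns Massari's theorem. We identify the regularity class which is equivalent with its hypothesis:

\begin{theo}[exact regularity class in Massari's theorem]\label{THEO:exact}
Let $n\ge2$ and $p\in(1,\infty)$, and let $U\subseteq\R^n$ be open.
\begin{enumerate}[label=\rm(\alph*)]
\item If $E$ has $C^1$ boundary in $U$, then condition \ref{IT:H} holds if and only if $E$ has boundary of class
\[
  W^{\frac{2p}{p+1},\,p+1}
\]
in $U$.
\item If $p>n$ and \ref{IT:H} holds, then $E$ has boundary of this class outside a relatively closed set $\Sigma\subseteq U$, which is empty for $n\le7$ and has Hausdorff dimension at most $n-8$ for $n\ge8$. In particular, for $n\le7$ and $p>n$, condition \ref{IT:H} holds if and only if $E$ has boundary of this class in $U$.
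\end{enumerate}
\end{theo}

In $n-1$ variables and for $p>n$, the space $W^{\frac{2p}{p+1},p+1}$ embeds into $C^{1,\frac{p-n}{p+1}}$. Thus Theorem \ref{THEO:exact} contains the limit-exponent theorem of \cite{SS24} and explains the exponent. Since every function of the class occurs, no stronger local regularity statement for the reduced boundary is possible.

For $p=n$, boundaries need not be $C^1$ \cite{GMT93}, but have H\"older parametrizations off a small set \cite{Pao98,AP99}. For $p<n$, they need not be manifolds near any point. Nevertheless, a form of Massari's theorem survives for all $p>1$. We write $\partial^\mathrm{e}E$ for the set of points at which $E$ has neither density $0$ nor density $1$.

\begin{theo}[partial regularity for all $p>1$]\label{THEO:partial}
Let $n\ge2$ and $p\in(1,\infty)$, and suppose that $E$ satisfies condition \ref{IT:H} in $U$. Consider $s\in[0,n-1]$ with $s>n-\min\{p,8\}$, and set
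\[
  \alpha:=\frac{p-n+s}{p+1}\,.
\]
Then, for $\mathcal H^s$-a.e.\ $x\in\partial^\mathrm{e}E\cap U$, there is a half-space $\Pi_x$ with $x\in\partial\Pi_x$ and
\begin{equation}\label{EQ:rate}
  |(E\sd\Pi_x)\cap B_r(x)|=o(r^{n+\alpha})\qquad\text{as }r\searrow0\,.
\end{equation}
Moreover, countably many $C^{1,\alpha}$ hypersurfaces cover $\partial^\mathrm{e}E\cap U$ up to an $\mathcal H^s$-null set.
\end{theo}

The case $s=0$ corresponds to Massari's theorem. The case $s=n-1$ is admissible for all $n$ and $p$ and shows that the boundary is rectifiable of class $C^{1,\frac{p-1}{p+1}}$. In this case the exponent in \eqref{EQ:rate} is optimal; see Remark \ref{REM:sharp}.

The proofs rest on the functional $P(F)+\lambda|E\sd F|$. It is a two-sided version of the functionals in \cite{BGT87,Bar94}, and it is known in image processing from \cite{CE05}; its relation with unions of balls is studied in \cite{DAG09}. Its minimizers have curvature bounded by $\lambda$. We show that $E$ has curvature in $L^p$ precisely if these minimizers approach $E$ in measure at the rate $\lambda^{-p}$, in an integrated sense. We then treat this approximation property as a nonlinear form of real interpolation between $L^1$ and $C^{1,1}$.

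Sections 2 and 3 contain preliminaries and conventions. In Section 4 we pass from half-spaces to balls, in Section 5 from balls to a curvature, and in Section 6 from a curvature back to half-spaces. Theorems \ref{THEO:main} and \ref{THEO:local} are deduced in Section 7, and Theorems \ref{THEO:exact} and \ref{THEO:partial} in Section 8.

\section{Preliminaries}

\subsection*{Generalities}

All sets under consideration are Lebesgue measurable. We write $x=(x',x_n)$, denote open balls in $\R^n$ and $\R^{n-1}$ by $B_r(x)$ and $B'_r(x')$, and omit the center if it is the origin. We set $A^r:=\{x\in\R^n:\dist(x,A)<r\}$. For sets of finite perimeter we refer to \cite{Mag12}.

We say that $E$ has \textbf{boundary of class \boldmath$X$} in $U$ if every point of $U$ has a neighborhood in which $E$ agrees, up to a rotation and a null set, with the subgraph of a function of class $X$. If $E$ has $C^1$ boundary in $U$, then $\beta_E(x,r)\to0$ as $r\searrow0$, locally uniformly in $x\in U$.

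The function $\beta_E=\beta_{E^\cc}$ is continuous and bounded by $|B_1|$. The infimum in its definition is attained, and we call a minimizing half-space optimal. We have
\begin{gather}
  r^n\beta_E(x,r)\le t^n\beta_E(y,t)\qquad\text{if }B_r(x)\subseteq B_t(y)\,,\label{EQ:mono}\\
  |\beta_E(x,r)-\beta_F(x,r)|\le r^{-n}|(E\sd F)\cap B_r(x)|\,.\label{EQ:lip}
\end{gather}
The quantity $\delta_E(\rho,A)$ is at most $|A|$. It is non-decreasing in $\rho$, since a ball is a union of balls of any smaller radius.

\subsection*{Half-spaces}

We write half-spaces as $\Pi=\{\ell>0\}$, where $\ell$ is affine with $|\D\ell|=1$. Indices of $\Pi$ and $\ell$ always correspond.

\begin{lemma}[comparison of half-spaces]\label{LEM:half}
There are positive constants $\kappa_0$, $c$, $C$, depending only on $n$, such that the following hold for all half-spaces $\Pi$, $\Pi'$ and all balls $B_r(x)$.
\begin{enumerate}[label=\rm(\alph*)]
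\item We have $|(\Pi\sd\Pi')\cap B_r(x)|\le Cr^{n-1}\sup_{B_r(x)}|\ell-\ell'|$.
\item If $|\ell(x)|\le\frac r2$ and $|(\Pi\sd\Pi')\cap B_r(x)|\le\kappa r^n$ with $\kappa\le\kappa_0$, then
$|\ell(x)-\ell'(x)|+r|\D\ell-\D\ell'|\le C\kappa r$.
\item If $\ell(x)\ge0$ and $\ell'(x)\ge0$, then $|\Pi\cap\Pi'\cap B_r(x)|\ge c\,r^{n-1}\min\big\{r,\max\{\ell(x),\ell'(x)\}\big\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We assume $x=0$ and $r=1$. Part (a) follows from $\Pi\sd\Pi'\subseteq\{|\ell|\le|\ell-\ell'|\}$.

For (b), we rotate so that $\Pi=\{y_n>t\}$ with $|t|\le\frac12$. If $\kappa_0$ is small, then by compactness $\Pi'=\{y_n>t+a(y')\}$ with an affine function $a$ such that $|a|\le\frac14$ on $B'_{1/2}$. Over $B'_{1/2}$, the region between the two hyperplanes lies in $B_1$. Hence $\|a\|_{L^1(B'_{1/2})}\le\kappa$, and (b) follows since all norms on the affine functions are equivalent.

For (c), we may assume $\ell(0)\ge\ell'(0)$. The set $\{y\in B_1:|\D\ell\cdot y|<\ell(0)\}$ lies in $\Pi$ and has measure at least $c\min\{1,\ell(0)\}$. It is symmetric about the origin, so at least half of it lies in $\Pi'$.
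\end{proof}

\subsection*{Massari's theorem and \boldmath$\lambda$-minimizers}

We use the following form of the results of \cite{Mas74,Mas75}; see also \cite{Tam84}.

\begin{theo}[Massari's regularity theorem]\label{THEO:Massari}
If $E$ has a variational mean curvature in $L^p_\loc(U)$ in $U$ with $p>n$, then $E$ has $C^1$ boundary in $U\setminus\Sigma$ for a relatively closed set $\Sigma\subseteq U$. For $n\le7$ this set is empty, and for $n\ge8$ it satisfies $\mathcal H^t(\Sigma)=0$ for all $t>n-8$.
\end{theo}

A set $F$ of locally finite perimeter in $U$ is a \textbf{\boldmath$\lambda$-minimizer} in $U$ if
\[
  P(F,W)\le P(G,W)+\lambda|F\sd G|\qquad\text{whenever }W\text{ is open and }F\sd G\Subset W\Subset U\,.
\]
This means that $\lambda(\one_F-\one_{F^\cc})$ is a variational mean curvature of $F$, so Theorem \ref{THEO:Massari} applies to $F$. If $F$ is a $\lambda$-minimizer in $B_{8r}(x)$, then $(F-x)/r$ is a $\lambda r$-minimizer in $B_8$. The next lemma records the standard compactness, density, and small-excess results; see \cite[Chapters 21, 22, 26]{Mag12}.

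\begin{lemma}[compactness and $\eps$-regularity]\label{LEM:known}
The class of $1$-minimizers in $B_8$ is compact in $L^1(B_8)$. Moreover, there is $\eps_0=\eps_0(n)\in(0,1]$ with the following property. Let $F$ be a $\lambda$-minimizer in $B_8$, let $\Pi=\{x_n<t\}$, and assume $\lambda+8^{-n}|(F\sd\Pi)\cap B_8|\le\eps_0$. If $|t|\ge3$, then $F\cap B_2$ or $F^\cc\cap B_2$ is a null set. If $|t|<3$, then $F$ agrees a.e.\ in $B'_4\times(-4,4)$ with the subgraph of a function $u\colon B'_4\to(-4,4)$ such that $\|\D u\|_{C^{0,1/4}(B'_4)}\le1$.
\end{lemma}

\subsection*{Fractional Sobolev spaces}

For $\sigma\in(1,2)$ and $q\in(1,\infty)$, the Sobolev--Slobodeckij space $W^{\sigma,q}$ is the Besov space $B^\sigma_{q,q}$. We need its description by the oscillations
\[
  \osc_u(x',r):=\inf_{a\text{ affine}}r^{1-n}\int_{B'_r(x')}|u-a|\dd y'\,,
\]
for which we refer to \cite{Dor85} and \cite[Section 3.5.1]{Tri92}.

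\begin{lemma}[characterization by oscillations]\label{LEM:Besov}
Let $\Omega\subseteq\R^{n-1}$ be open. A function $u\in C^1(\Omega)$ belongs to $W^{\sigma,q}_\loc(\Omega)$ if and only if, for every compact $K\subseteq\Omega$, there is $r_0>0$ such that
\[
  \int_0^{r_0}\int_K\osc_u(x',r)^q\,r^{-\sigma q-1}\dd x'\dd r<\infty\,.
\]
\end{lemma}

\section{Overall assumptions and settings}

From now on we fix $n\ge2$, $p\in(1,\infty)$, and a set $E\subseteq\R^n$, and we abbreviate
\[
  q:=p+1\,.
\]
We also fix an exponent $\gamma$ such that
\begin{equation}\label{EQ:gamma}
  p<\gamma q<q\,,\qquad\text{and in addition }\gamma q<8\text{ if }p<8\,.
\end{equation}
Unless we indicate otherwise, positive constants $c$ and $C$ depend only on $n$ and $p$ and may change from line to line. The construction of a curvature will be carried out in two settings at once.

\begin{setting}\label{SET:global}
We have $V=U=\R^n$ and $|E|<\infty$.
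\end{setting}

\begin{setting}\label{SET:local}
The sets $V\Subset U$ are non-empty, open, and bounded, and $E$ is arbitrary.
\end{setting}

\section{Approximation by unions of balls}

The first estimate is purely geometric. We stop at the cubes where $E$ is less flat than a ball of radius $\rho$, and we show that a stopping cube of side $s$ causes an error of only $s^{n+1}/\rho$.

\begin{prop}[approximation by unions of balls]\label{PROP:balls}
For all $A\subseteq\R^n$ and $\rho>0$, we have
\[
  \delta_E(\rho,A)\le\frac C\rho\,\Big|\Big\{(x,r)\in A^{C\rho}\times(0,C\rho)\,:\,\beta_E(x,r)>\frac{c\,r}\rho\Big\}\Big|\,,
\]
where the measure on the right-hand side is the Lebesgue measure of $\R^{n+1}$.
\end{prop}

\begin{proof}
\emph{Step 1: Good and bad cubes.} We tile $\R^n$ with half-open cubes of side $\rho$ and subdivide them dyadically. For a cube $Q$ of side $s$, let $B_Q$ be the concentric ball of radius $(4+\sqrt n)s$, and choose a half-space $\Pi_Q$ which is optimal for $E$ in $B_Q$. Note that $B_{4s}(x)\subseteq B_Q$ for $x\in Q$. We call $Q$ good if
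\[
  |(E\sd\Pi_Q)\cap B_Q|\le\eps\,\frac{s^{n+1}}\rho\,,
\]
and bad otherwise. The small number $\eps=\eps(n)>0$ is determined in Steps 2 and 3, where the constants do not depend on it.

Given $x\in\R^n$, let $Q_k$ be the cube of side $s_k:=2^{-k}\rho$ which contains $x$, and put $\Pi_k:=\Pi_{Q_k}$. We define $E_+$ as the set of all $x$ for which there is $j\ge0$ such that
\begin{equation}\label{EQ:cert}
  Q_0,\dots,Q_j\text{ are good}\qquad\text{and}\qquad\ell_j(x)\ge\frac{s_j^2}\rho\,.
\end{equation}
The set $E_-$ is defined in the same way with $-\ell_j$ in place of $\ell_j$. Both are Borel sets.

\smallskip

\emph{Step 2: One half-space for all scales.} We claim that for each $x\in E_+$ there are a half-space $\Pi_x$ and a radius $r_x\in(0,\rho]$ such that
\begin{equation}\label{EQ:chain}
  \ell_x(x)\ge\frac{r_x^2}\rho\qquad\text{and}\qquad|(E\sd\Pi_x)\cap B_r(x)|\le C\eps\,\frac{r^{n+1}}\rho\quad\text{for all }r\in[r_x,4\rho]\,.
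\end{equation}
We take the smallest $j$ with \eqref{EQ:cert} and set $\Pi_x:=\Pi_j$ and $r_x:=s_j$. For $j=0$ the claim is clear, so let $j\ge1$. As the cubes are good, we have
\begin{equation}\label{EQ:step}
  |(\Pi_{k-1}\sd\Pi_k)\cap B_{4s_k}(x)|\le C\eps\,\frac{s_k^{n+1}}\rho\le C\eps s_k^n\qquad\text{for }1\le k\le j\,.
\end{equation}
We first check that $|\ell_k(x)|\le s_k$ for $0\le k<j$. The minimality of $j$ gives $\ell_{j-1}(x)<s_{j-1}$. If we had $\ell_{j-1}(x)<-s_{j-1}$, then $B_{2s_j}(x)$ would be disjoint from $\Pi_{j-1}$, while at least half of this ball lies in $\Pi_j$. For small $\eps$ this contradicts \eqref{EQ:step}. Next, if $|\ell_k(x)|\le s_k$ for some $k\in\{1,\dots,j-1\}$, then \eqref{EQ:step} and Lemma \ref{LEM:half}(b) yield $|\ell_{k-1}(x)|\le s_k+C\eps s_k\le s_{k-1}$. The assertion follows by downward induction.

In particular, $|\ell_{k-1}(x)|\le2s_k$ for all $1\le k\le j$. Lemma \ref{LEM:half}(b) in $B_{4s_k}(x)$ therefore gives
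\[
  |\ell_k(x)-\ell_{k-1}(x)|+s_k|\D\ell_k-\D\ell_{k-1}|\le C\eps\,\frac{s_k^2}\rho\qquad\text{for }1\le k\le j\,.
\]
Summing geometric series, we obtain $|\ell_j-\ell_k|\le C\eps s_k^2/\rho$ on $B_{4s_k}(x)$ for $0\le k\le j$. Since $Q_k$ is good, Lemma \ref{LEM:half}(a) now shows $|(E\sd\Pi_j)\cap B_{4s_k}(x)|\le C\eps s_k^{n+1}/\rho$. Every $r\in[s_j,4\rho]$ lies in $[s_k,4s_k]$ for some $k\le j$, and \eqref{EQ:chain} follows.

By symmetry, for each $y\in E_-$ there are $\Pi'_y$ and $r'_y\in(0,\rho]$ which satisfy \eqref{EQ:chain} at $y$ with $E^\cc$ in place of $E$.

\smallskip

\emph{Step 3: The balls.} We set
\[
  G:=\bigcup_{x\in E_+}B_\rho(x+\rho\,\D\ell_x)
\]
and claim $G\cap E_-=\emptyset$. Suppose that $y\in E_-$ lies in the ball associated with $x\in E_+$. Then $|x-y|<2\rho$ and $\D\ell_x\cdot(y-x)>|x-y|^2/(2\rho)$. Consequently,
\[
  \ell_x(y)\ge\frac{r_x^2}\rho+\frac{|x-y|^2}{2\rho}\qquad\text{and}\qquad\ell'_y(y)\ge\frac{(r'_y)^2}\rho\,.
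\]
Let $r:=\max\{|x-y|,r_x,r'_y\}\le2\rho$. Both numbers $\ell_x(y)$ and $\ell'_y(y)$ are positive, and one of them is at least $r^2/(2\rho)$, where $r^2/(2\rho)\le r$. Lemma \ref{LEM:half}(c) gives
\[
  |\Pi_x\cap\Pi'_y\cap B_r(y)|\ge c\,\frac{r^{n+1}}\rho\,.
\]
However, this set is contained in the union of $(\Pi_x\setminus E)\cap B_{2r}(x)$ and $(\Pi'_y\cap E)\cap B_r(y)$. By Step 2 its measure is at most $C\eps r^{n+1}/\rho$. We fix $\eps$ so small that this is a contradiction.

Each $x\in E_+$ lies on the boundary of a ball contained in $G$, so $G$ has positive lower density at $x$. By Lebesgue's density theorem, $|E_+\setminus G|=0$. Up to a null set we thus have
\begin{equation}\label{EQ:incl}
  E\sd G\subseteq(E\setminus E_+)\cup(E^\cc\setminus E_-)\,.
\end{equation}

\smallskip

\emph{Step 4: Estimate of the error.} Let $x\in E$ be a point of density $1$ which lies in no bad cube. Then $|B_{4s_k}(x)\setminus\Pi_k|=o(s_k^n)$. Hence $\ell_k(x)\ge s_k\ge s_k^2/\rho$ for large $k$, and $x\in E_+$. Thus $E\setminus E_+$ is covered, up to a null set, by the maximal bad cubes, which are pairwise disjoint. For such a cube $Q$ of side $s$ we claim
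\begin{equation}\label{EQ:err}
  |Q\cap(E\setminus E_+)|\le C\,\frac{s^{n+1}}\rho\,.
\end{equation}
This is trivial if $s=\rho$. Otherwise the parent $\widehat Q$ of $Q$ and all its ancestors are good, and we have $\ell_{\widehat Q}<4s^2/\rho$ on $Q\setminus E_+$. So the set in \eqref{EQ:err} lies in the union of $(E\setminus\Pi_{\widehat Q})\cap Q$ and $\{0\le\ell_{\widehat Q}<4s^2/\rho\}\cap Q$, and \eqref{EQ:err} follows.

The same reasoning applies to $E^\cc\setminus E_-$. Moreover, exchanging the roles of $E$ and $E^\cc$ gives a union of balls for $E^\cc$ with the same right-hand side in \eqref{EQ:incl}. Hence $\delta_E(\rho,A)\le\frac C\rho\sum s^{n+1}$, where the sum extends over the maximal bad cubes which meet $A$.

Finally, let $\Lambda:=4+2\sqrt n$. If $Q$ is bad, $x\in Q$, and $r\in(\Lambda s,2\Lambda s)$, then $B_Q\subseteq B_r(x)$, and \eqref{EQ:mono} gives $\beta_E(x,r)>cr/\rho$. For maximal bad cubes, the sets $Q\times(\Lambda s,2\Lambda s)$ are disjoint and have measure $\Lambda s^{n+1}$. This proves the proposition.
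\end{proof}

\section{Construction of a variational mean curvature}

Next we show that approximation by unions of balls produces a curvature. No regularity theory enters here.

\begin{prop}[existence of a curvature in $L^p$]\label{PROP:curv}
In Setting \ref{SET:global}, we have $\mathcal K_p(E)\le C\,\mathcal R_p(E)$. In Setting \ref{SET:local}, if $\int_0^1\delta_E(\rho,U)\rho^{-p-1}\dd\rho<\infty$, then $E$ has a variational mean curvature $H\in L^p(V)$ in $V$.
\end{prop}

\begin{proof}
In Setting \ref{SET:global} we assume $\mathcal R_p(E)<\infty$ and put $\lambda_0:=0$ and $\phi:\equiv1$. In Setting \ref{SET:local} we put $\lambda_0:=1/\dist(V,U^\cc)$ and $\phi:=\min\{1,\lambda_0\dist(\,\cdot\,,U^\cc)\}$. In both cases $U=\{\phi>0\}$, $\phi=1$ on $V$, and $|\D\phi|\le\lambda_0$. We write $|A|_U:=|A\cap U|$ and
\[
  P_\phi(F):=\int_U\phi\dd|\D\one_F|\,,
\]
with $P_\phi(F):=\infty$ if $F$ does not have locally finite perimeter in $U$. By assumption,
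\[
  M:=\int_{4\lambda_0}^\infty\delta_E\Big(\frac{4n}\mu,U\Big)\mu^{p-1}\dd\mu<\infty\,,
\]
and in Setting \ref{SET:global} we have $M=(4n)^p\mathcal R_p(E)$.

\smallskip

\emph{Step 1: A penalized problem.} For $\lambda>4\lambda_0$, we set
\[
  e(\lambda):=\min_F\big(P_\phi(F)+\lambda|E\sd F|_U\big)\,.
\]
The empty set gives a finite value, and a minimizer $F_\lambda$ exists by local compactness and lower semicontinuity. We claim
\begin{equation}\label{EQ:m}
  |E\sd F_\lambda|_U\le4\,\delta_E(\rho,U)\qquad\text{with }\rho:=\frac{4n}\lambda\,.
\end{equation}

Consider a ball $B=B_\rho(x_0)$ and the field $z(x):=\phi(x)(x-x_0)/\rho$. On $B\cap U$ we have $|z|\le\phi$ and $\divv z\le\frac n\rho+\lambda_0\le\frac\lambda2$. For every $F$ with $P_\phi(F)<\infty$, the Gauss--Green formula gives
\[
  P_\phi(B)=\int_{B\cap U}\divv z\dd x\qquad\text{and}\qquad P_\phi(F\cap B)\ge\int_{F\cap B\cap U}\divv z\dd x\,.
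\]
(In Setting \ref{SET:local}, apply it with $(\phi-\eta)_+$ in place of $\phi$ and let $\eta\searrow0$.) Combining this with $P_\phi(F\cup B)+P_\phi(F\cap B)\le P_\phi(F)+P_\phi(B)$, we get
\[
  P_\phi(F\cup B)\le P_\phi(F)+\frac\lambda2|B\setminus F|_U\,.
\]
By adding one ball at a time, this inequality extends to finite unions $G$ of balls of radius $\rho$ in place of $B$. We compare $F_\lambda$ with $F_\lambda\cup G$. With $N:=G\setminus F_\lambda$, we find
\[
  0\le\frac\lambda2|N|_U+\lambda\big(|N\setminus E|_U-|N\cap E|_U\big)=2\lambda|N\setminus E|_U-\frac\lambda2|N|_U\,.
\]
Thus $|G\setminus F_\lambda|_U\le4|G\setminus E|_U$. Every union of open balls is a countable one, so by monotone convergence this holds for all unions $G$ of balls of radius $\rho$. It follows that
\[
  |E\setminus F_\lambda|_U\le|E\setminus G|_U+|G\setminus F_\lambda|_U\le4|E\sd G|_U\,.
\]
Since $F_\lambda^\cc$ solves the same problem for $E^\cc$, we also have $|F_\lambda\setminus E|_U\le4|E^\cc\sd G|_U$ for all such $G$. This proves \eqref{EQ:m}.

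\smallskip

\emph{Step 2: An inequality for the perimeter.} As an infimum of non-decreasing affine functions, $e$ is concave and non-decreasing. The affine function associated with $F_\lambda$ touches $e$ at $\lambda$, so $e'(\lambda)=|E\sd F_\lambda|_U$ wherever $e$ is differentiable. By \eqref{EQ:m},
\[
  \sup e\le e(\lambda)+\omega(\lambda)\,,\qquad\text{where}\qquad\omega(\lambda):=4\int_\lambda^\infty\delta_E\Big(\frac{4n}\mu,U\Big)\dd\mu\le4\lambda^{1-p}M\,.
\]
In particular, $e$ is bounded. Hence $|E\sd F_\lambda|_U\to0$ as $\lambda\to\infty$, and lower semicontinuity gives $P_\phi(E)\le\sup e<\infty$. So $E$ has locally finite perimeter in $U$, and
\begin{equation}\label{EQ:per}
  P_\phi(E)\le P_\phi(F)+\lambda|E\sd F|_U+\omega(\lambda)\qquad\text{for all sets }F\text{ and all }\lambda>4\lambda_0\,.
\end{equation}

\smallskip

\emph{Step 3: Duality.} Let $p':=\frac p{p-1}$. We define a convex functional $J\colon L^{p'}(U)\to(-\infty,\infty]$ with $J(0)=0$ by
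\[
  J(v):=\int_U\phi\dd|\D(\one_E+v)|-P_\phi(E)\,,
\]
where $J(v):=\infty$ if $v\notin BV_\loc(U)$. Given $v$ with $J(v)<\infty$ and $b>0$, we apply \eqref{EQ:per} for $t\in(0,1)$ with
\[
  F=F^t:=\{\one_E+v>t\}\qquad\text{and}\qquad\lambda=\lambda(t):=4\lambda_0+b\min\{t,1-t\}^{p'-1}\,.
\]
By the coarea formula,
\[
  -J(v)\le\int_0^1\lambda(t)|E\sd F^t|_U\dd t+\int_0^1\omega(\lambda(t))\dd t\,.
\]
For fixed $x\in U$, the levels $t\in(0,1)$ with $x\in E\sd F^t$ form an interval of length at most $|v(x)|$ which is adjacent to $0$ or $1$. On this interval, $\min\{t,1-t\}\le|v(x)|$. So the first integral is at most $4\lambda_0\|v\|_{L^1(U)}+b\|v\|_{L^{p'}(U)}^{p'}$, where the first summand is absent in Setting \ref{SET:global}. Since $|\{t\in(0,1):\lambda(t)<\mu\}|\le2(\mu/b)^{p-1}$, Fubini's theorem bounds the second integral by $8b^{1-p}M$. Optimizing in $b$, we arrive at
\[
  J(v)\ge-L\|v\|_{L^{p'}(U)}\qquad\text{for all }v\in L^{p'}(U)\,,
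\]
with $L:=9M^{1/p}$ in Setting \ref{SET:global} and $L:=9M^{1/p}+4\lambda_0|U|^{1/p}$ in Setting \ref{SET:local}.

The functional $v\mapsto\inf_w\big(J(w)+L\|v-w\|_{L^{p'}(U)}\big)$ is therefore finite, convex, and $L$-Lipschitz. It is bounded above by $J$ and vanishes at $0$. By the Hahn--Banach theorem it has a subgradient at $0$. Thus there is $H\in L^p(U)$ with $\|H\|_{L^p(U)}\le L$ and
\begin{equation}\label{EQ:subgrad}
  J(v)\ge\int_UHv\dd x\qquad\text{for all }v\in L^{p'}(U)\,.
\end{equation}
For $E\sd F\Subset W\Subset V$ and $v=\one_F-\one_E$, this reads $\mathcal F_H^W(E)\le\mathcal F_H^W(F)$, because $\phi=1$ on $V$.
\end{proof}

\section{Flatness estimates}

We now estimate $\beta_E$ in terms of a given curvature. The regularity theory is applied only to $\lambda$-minimizers which approximate $E$.

\subsection{Estimates for \texorpdfstring{\boldmath$\lambda$}{lambda}-minimizers}

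\begin{lemma}[decay in the flat case]\label{LEM:flat}
If $F$ is a $\lambda$-minimizer in $B_8$ with $\beta_F(0,8)+\lambda\le\eps_0$, then
\[
  \beta_F(y,\theta)\le C\theta^\gamma\big(\beta_F(0,8)+\lambda\big)\qquad\text{for all }y\in B_1\text{ and }\theta\in(0,1]\,.
\]
\end{lemma}

\begin{proof}
After a rotation, $\{x_n<t\}$ is optimal in $B_8$, and we apply Lemma \ref{LEM:known}. If $|t|\ge3$, then $\beta_F(y,\theta)=0$. Otherwise $F$ is given by the function $u$ of that lemma, and $\|u-t\|_{L^1(B'_4)}\le8^n\beta_F(0,8)$. Comparison with the subgraphs of $u+\eta\varphi$ for $\varphi\in C^1_\cc(B'_4)$ and $\eta\to0$ shows
\[
  \divv\frac{\D u}{\sqrt{1+|\D u|^2}}=h\quad\text{in }B'_4\qquad\text{with }\|h\|_{L^\infty}\le\lambda\,.
\]
By difference quotients, $u\in W^{2,2}_\loc$. So $u-t$ is a strong solution of a linear, uniformly elliptic equation $a_{ij}\D_{ij}(u-t)=h$ whose coefficients have controlled $C^{0,1/4}$ norm. The interior $W^{2,m}$ theory for all $m<\infty$, the local maximum principle \cite[Chapter 9]{GT01}, and Morrey's embedding give
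\[
  \|\D u\|_{C^{0,\gamma}(B'_2)}\le C\big(\|u-t\|_{L^1(B'_4)}+\lambda\big)\,.
\]
The claim follows by comparing $F$ in $B_\theta(y)$ with the subgraph of the first-order Taylor polynomial of $u$ at $y'$.
\end{proof}

Without flatness, the decay still holds on average. This is the only place where \eqref{EQ:dim} is needed. The lemma is a weak form of the estimates of \cite{CN13}, and we derive it from Theorem \ref{THEO:Massari} by a standard covering argument.

\begin{lemma}[decay on average]\label{LEM:average}
Under \eqref{EQ:dim}, every $1$-minimizer $F$ in $B_8$ satisfies
\[
  \int_{B_1}\beta_F(y,\theta)^q\dd y\le C\theta^{\gamma q}\qquad\text{for all }\theta>0\,.
\]
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the class of $1$-minimizers in $B_8$. Since $\beta_F$ is bounded, the quantity
\[
  S(\theta):=\sup_{F\in\mathcal M}\,\sup_{t\ge\theta}\,t^{-\gamma q}\int_{B_1}\beta_F(y,t)^q\dd y
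\]
is finite for each $\theta>0$.

Fix $F_0\in\mathcal M$ with singular set $\Sigma$ as in Theorem \ref{THEO:Massari}. Either $\Sigma$ is empty, or $n\ge8$ and $p<8$. In the latter case $\mathcal H^{n-\gamma q}(\Sigma)=0$ by \eqref{EQ:gamma}. So we can cover $\Sigma\cap\overline{B_1}$ with finitely many balls $B_{r_i}(x_i)$, possibly none, such that $x_i\in\overline{B_1}$, $r_i\le\frac12$, and $\sum_ir_i^{n-\gamma q}\le\frac12$. We cover the remaining compact part of $\overline{B_1}$ with finitely many balls $B_{\rho_k}(y_k)$ such that $y_k\in\overline{B_1}$, $\rho_k\le\frac12$, and
\[
  \beta_{F_0}(y_k,8\rho_k)+\rho_k<\eps_0\,.
\]
By \eqref{EQ:lip}, these strict inequalities persist for all $F\in\mathcal M$ in an $L^1(B_8)$ neighborhood of $F_0$. For such $F$, Lemma \ref{LEM:flat} gives $\beta_F(y,t)\le C(t/\rho_k)^\gamma$ for $y\in B_{\rho_k}(y_k)$ and $t\le\rho_k$, and for $t>\rho_k$ this bound is trivial. Moreover, $(F-x_i)/r_i\in\mathcal M$. By scaling we obtain, for all $t\ge\theta$,
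\[
  t^{-\gamma q}\int_{B_1}\beta_F(y,t)^q\dd y\le C(F_0)+\sum_ir_i^{n-\gamma q}\,S(t/r_i)\le C(F_0)+\frac12S(\theta)\,.
\]
By compactness, finitely many of the neighborhoods cover $\mathcal M$. Hence $S(\theta)\le C+\frac12S(\theta)$ with $C$ independent of $\theta$, and the claim follows.
\end{proof}

These estimates pass to an arbitrary set which is close in measure to a $\lambda$-minimizer.

\begin{lemma}[improvement of flatness]\label{LEM:improve}
Let $F$ be a $\lambda$-minimizer in $B_{8r}(x)$, let $\theta\in(0,1]$, and put
\[
  T:=\lambda r+r^{-n}|(E\sd F)\cap B_{8r}(x)|\,.
\]
If $\beta_E(x,8r)\le\frac{\eps_0}2$, then
\begin{equation}\label{EQ:sup}
  \sup_{y\in B_r(x)}\beta_E(y,\theta r)\le C\theta^\gamma\beta_E(x,8r)+C\theta^{-n}T\,.
\end{equation}
If $\beta_E(x,8r)\le\frac{\eps_0}2$ or \eqref{EQ:dim} holds, then
\begin{equation}\label{EQ:mean}
  \frac1{|B_r|}\int_{B_r(x)}\beta_E(y,\theta r)^q\dd y\le C\theta^{\gamma q}\beta_E(x,8r)^q+C\theta^{-nq}T^q\,.
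\end{equation}
\end{lemma}

\begin{proof}
Both claims are trivial for $T>\frac{\eps_0}2$, so let $T\le\frac{\eps_0}2$. By \eqref{EQ:lip}, we have
\[
  \beta_F(x,8r)+\lambda r\le\beta_E(x,8r)+T\qquad\text{and}\qquad\beta_E(y,\theta r)\le\beta_F(y,\theta r)+\theta^{-n}T\quad\text{for }y\in B_r(x)\,.
\]
If $\beta_E(x,8r)\le\frac{\eps_0}2$, then Lemma \ref{LEM:flat} applies to $(F-x)/r$ and yields \eqref{EQ:sup}, hence also \eqref{EQ:mean}. If $\beta_E(x,8r)>\frac{\eps_0}2$ and \eqref{EQ:dim} holds, we use Lemma \ref{LEM:average} instead, which is possible since $\lambda r\le1$.
\end{proof}

\subsection{Estimates for sets with curvature in \texorpdfstring{\boldmath$L^p$}{Lp}}

\begin{lemma}[approximation by $\lambda$-minimizers]\label{LEM:approx}
Let $H$ be a variational mean curvature of $E$ in $U$, and let $W\Subset U$ be open. For every $\lambda>0$ there is a $\lambda$-minimizer $F_\lambda$ in $W$ such that
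\[
  |E\sd F_\lambda|\le\frac2\lambda\int_W\Big(|H|-\frac\lambda2\Big)_+\dd x\,.
\]
\end{lemma}

\begin{proof}
Choose an open set $W'$ with $W\Subset W'\Subset U$. By the direct method, there is a minimizer $F_\lambda$ of $P(F,W')+\lambda|E\sd F|$ among all $F$ with $E\sd F\subseteq W$. By the triangle inequality, it is a $\lambda$-minimizer in $W$. We compare $F_\lambda$ with $E$ and then use Definition \ref{DEF:vmc} to get
\[
  \lambda|E\sd F_\lambda|\le P(E,W')-P(F_\lambda,W')\le\int_{E\sd F_\lambda}|H|\dd x\le\frac\lambda2|E\sd F_\lambda|+\int_W\Big(|H|-\frac\lambda2\Big)_+\dd x\,.\qedhere
\]
\end{proof}

The decisive point in the next proof is that $\lambda$ is chosen separately for each ball. The weak-type estimate in Step 1 is of the kind used in \cite{CDDD03}.

\begin{prop}[summability of the flatness numbers]\label{PROP:sum}
Let $H\in L^p_\loc(U)$ be a variational mean curvature of $E$ in $U$, and let $V$ be open with $V^{10R}\Subset U$ for some $R>0$. Assume \eqref{EQ:dim}, or assume $\beta_E(x,8r)\le\frac{\eps_0}2$ for all $x\in V^{2R}$ and $r\le R$. Then
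\[
  \int_0^R\int_V\bigg(\frac{\beta_E(x,r)}r\bigg)^q\dd x\dd r\le C\int_{V^{10R}}|H|^p\dd x+CR^{-p}|E\cap V^{16R}|\,.
\]
\end{prop}

\begin{proof}
\emph{Step 1: Choice of $\lambda$.} For $\lambda\in2^{\mathbb Z}$, let $F_\lambda$ be given by Lemma \ref{LEM:approx} with $W:=V^{10R}$, and let $N_\lambda:=E\sd F_\lambda$. For $(x,r)\in Z:=V^{2R}\times(0,R)$ we have $B_{8r}(x)\subseteq W$, and we define
\[
  a(x,r):=\inf_{\lambda\in2^{\mathbb Z}}\big(\lambda+r^{-n-1}|N_\lambda\cap B_{8r}(x)|\big)\,.
\]
We claim
\begin{equation}\label{EQ:a}
  \int_Za^q\dd x\dd r\le C\int_W|H|^p\dd x\,.
\end{equation}
If $\lambda\in2^{\mathbb Z}$ and $a(x,r)>2\lambda$, then $|N_\lambda\cap B_{8r}(x)|>\lambda r^{n+1}$. By Vitali's covering lemma, we select from these balls a disjoint family $B_{8r_i}(x_i)$ such that each ball $B_{8r}(x)$ with $a(x,r)>2\lambda$ meets some $B_{8r_i}(x_i)$ with $r\le2r_i$. Then $(x,r)\in B_{24r_i}(x_i)\times(0,2r_i]$, and therefore
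\[
  |\{(x,r)\in Z:a(x,r)>2\lambda\}|\le C\sum_ir_i^{n+1}\le\frac C\lambda|N_\lambda|\,.
\]
With Lemma \ref{LEM:approx} and $q-2=p-1>0$, we infer
\[
  \int_Za^q\dd x\dd r\le C\sum_{\lambda\in2^{\mathbb Z}}\lambda^{q-1}|N_\lambda|\le C\int_W|H|\sum_{\lambda\in2^{\mathbb Z},\,\lambda<2|H|}\lambda^{p-1}\dd x\le C\int_W|H|^p\dd x\,.
\]

\smallskip

\emph{Step 2: Absorption.} We apply \eqref{EQ:mean} with each $F_\lambda$ and take the infimum. For $(x,r)\in Z$ and $\theta\in(0,1]$, this gives \eqref{EQ:mean} with $T=r\,a(x,r)$. We set
\[
  \Theta(r):=r^{-p}\int_{V^r}\beta_E(y,r)^q\dd y\,.
\]
For $y\in V^{\theta r}$ we have $B_r(y)\subseteq V^{2r}$. Integrating \eqref{EQ:mean} over $x\in V^{2r}$ and using Fubini's theorem, we thus obtain
\[
  \Theta(\theta r)\le C\theta^{\gamma q-p}\,\Theta(8r)+C\theta^{-nq-p}\,r\int_{V^{2R}}a(x,r)^q\dd x\qquad\text{for }r<R\,.
\]
Since $\gamma q>p$, we can fix $\theta=\theta(n,p)$ such that the first coefficient is at most $\frac12$. We integrate over $(t,R)$ with respect to $\frac{\mathrm dr}r$ and use \eqref{EQ:a} to find
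\[
  \int_{\theta t}^{\theta R}\Theta\,\frac{\mathrm dr}r\le\frac12\int_{\theta t}^{8R}\Theta\,\frac{\mathrm dr}r+C\int_W|H|^p\dd x\,.
\]
For $t>0$ all terms are finite. We absorb and let $t\searrow0$, which gives
\[
  \int_0^R\Theta\,\frac{\mathrm dr}r\le2\int_{\theta R}^{8R}\Theta\,\frac{\mathrm dr}r+C\int_W|H|^p\dd x\,.
\]
Finally, $\beta_E(y,r)^q\le Cr^{-n}|E\cap B_r(y)|$ implies $\Theta(r)\le Cr^{-p}|E\cap V^{2r}|$. This bounds the first term on the right-hand side as claimed.
\end{proof}

\section{Proofs of the characterization theorems}

\subsection{The global and the local characterization}

We multiply the estimate of Proposition \ref{PROP:balls} by $\rho^{-p-1}$ and integrate. Since a pair $(x,r)$ contributes only for $\rho>cr/\beta_E(x,r)$, Fubini's theorem gives
\begin{equation}\label{EQ:RB}
  \int_0^{\rho_0}\frac{\delta_E(\rho,A)}{\rho^{p+1}}\dd\rho\le C\int_0^{C\rho_0}\int_{A^{C\rho_0}}\bigg(\frac{\beta_E(x,r)}r\bigg)^q\dd x\dd r\qquad\text{for all }\rho_0>0\,.
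\end{equation}

\begin{proof}[Proof of Theorem \ref{THEO:main}]
The first inequality is Proposition \ref{PROP:curv}. The second one is \eqref{EQ:RB} with $A=\R^n$ and $\rho_0\to\infty$. For the third one, we apply Proposition \ref{PROP:sum} to any variational mean curvature $H\in L^p(\R^n)$, with $V=B_R$. The last term there is at most $CR^{-p}|E|$ and vanishes as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THEO:local}]
Since $\beta_E$ and $\delta_E(\,\cdot\,,V)$ are bounded, only small radii matter in \ref{IT:R} and \ref{IT:B}. So \eqref{EQ:RB} with small $\rho_0$ shows that \ref{IT:B} implies \ref{IT:R}. Given $V\Subset U$, choose an open set $U'$ with $V\Subset U'\Subset U$. Proposition \ref{PROP:curv} for the pair $V\Subset U'$ shows that \ref{IT:R} implies \ref{IT:H}. If \eqref{EQ:dim} holds or $E$ has $C^1$ boundary in $U$, then Proposition \ref{PROP:sum} applies in $U'$ for small $R$ and shows that \ref{IT:H} implies \ref{IT:B}.

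Now let $n\ge8$ and $p\ge8$, and consider
\[
  E:=\{x\in\R^n:x_1^2+x_2^2+x_3^2+x_4^2<x_5^2+x_6^2+x_7^2+x_8^2\}\,.
\]
This is the product of the Simons cone with $\R^{n-8}$. It minimizes perimeter \cite{BDG69}, so \ref{IT:H} holds with $H=0$.

There is $\eta\in(0,1)$ such that every unit ball $B$ which meets $B_\eta$ satisfies $|(B\setminus E)\cap B_1|\ge\eta$. Otherwise, by compactness, there would be a unit ball $B$ with $0\in\overline B$ and $|(B\setminus E)\cap B_1|=0$. The cone $E$ would then contain a half-space up to a null set. This is impossible, since $E=-E$ and $|E^\cc|>0$.

Every union $G$ of unit balls either misses $B_\eta$ or contains such a ball $B$. In both cases $|(E\sd G)\cap B_1|\ge c$. For small $\rho$, the ball $B_1$ contains at least $c\rho^{8-n}$ disjoint balls of radius $\rho$ with centers in $\{0\}\times\R^{n-8}$. Scaling and translation invariance thus give $\delta_E(\rho,B_1)\ge c\rho^8$. So \ref{IT:R} fails, and consequently \ref{IT:B} fails as well.
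\end{proof}

\subsection{The model situations}\label{SUBSEC:models}

In situation \ref{IT:A}, let $E$ be a bounded $C^{1,\alpha}$ domain. For $r\le1$ we have $\beta_E(x,r)\le C(E)r^\alpha$, and $\beta_E(\,\cdot\,,r)$ vanishes outside $(\partial E)^r$, a set of measure at most $C(E)r$. The radii $r>1$ give a finite contribution to $\mathcal B_p(E)$, because $|E|<\infty$. Hence $\mathcal B_p(E)<\infty$ if $(1-\alpha)q<2$, that is, if $p<\frac{1+\alpha}{1-\alpha}$. That this range is optimal is shown in Remark \ref{REM:sharp}.

In situation \ref{IT:Aff}, an invertible affine map $\Phi$ sends half-spaces to half-spaces. So there is a constant $\Lambda=\Lambda(\Phi)$ with $\beta_{\Phi(E)}(\Phi(x),r)\le C(\Phi)\beta_E(x,\Lambda r)$. It follows that $\mathcal B_p(\Phi(E))\le C(\Phi)\mathcal B_p(E)$, and Theorem \ref{THEO:main} applies.

In situation \ref{IT:TV}, condition \eqref{EQ:dim} holds since $p=2$. A subgradient of the total variation at $\one_E$ is a variational mean curvature of $E$, so its existence implies $\mathcal B_2(E)<\infty$. Conversely, if $\mathcal B_2(E)<\infty$, then $\mathcal R_2(E)<\infty$, and \eqref{EQ:subgrad} provides a subgradient.

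\section{The exact regularity class in Massari's theorem and partial regularity}

Throughout this section we write
\[
  \sigma:=\frac{2p}{p+1}\in(1,2)\,,\qquad\text{so that}\qquad\sigma q+1=2q-1\,.
\]

\begin{proof}[Proof of Theorem \ref{THEO:exact}]
Suppose that $E$ has $C^1$ boundary in $U$. By Theorem \ref{THEO:local}, condition \ref{IT:H} is equivalent with \ref{IT:B}, and \ref{IT:B} can be checked near each point separately. It is trivial away from the boundary. So it suffices to consider an open cylinder $\Omega\times I$ in which $E$ is the subgraph of a $C^1$ function $u\colon\Omega\to I$, and to show that \ref{IT:B} holds in this cylinder if and only if $u\in W^{\sigma,q}_\loc(\Omega)$.

Let $x$ range over a compact subset of the cylinder, let $L$ bound $|\D u|$ near the corresponding points $x'$, and let $r$ be small. Comparison with subgraphs of affine functions gives
\begin{equation}\label{EQ:up}
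  \beta_E(x,r)\le\frac{\osc_u(x',r)}r\,,\qquad\text{and}\qquad\beta_E(x,r)=0\quad\text{if }|x_n-u(x')|>(1+L)r\,.
\end{equation}

Conversely, let $|x_n-u(x')|\le r$ and $\Lambda:=4(1+L)$. In $B_{\Lambda r}(x)$, the set $E$ differs from its tangent half-space at $(x',u(x'))$ by a set of measure $o(r^n)$, uniformly in $x$. The same is then true for an optimal half-space in this ball. By Lemma \ref{LEM:half}(b), for small $r$ the optimal half-space is the subgraph of an affine function $a$ with $|u-a|\le r$ on $B'_r(x')$. Over $B'_r(x')$, the region between the graphs of $u$ and $a$ lies in $B_{\Lambda r}(x)$. Therefore,
\begin{equation}\label{EQ:low}
  \frac{\osc_u(x',r)}r\le\Lambda^n\beta_E(x,\Lambda r)\qquad\text{if }|x_n-u(x')|\le r\,.
\end{equation}

We integrate \eqref{EQ:up} and \eqref{EQ:low} in $x_n$ and find that \ref{IT:B} is equivalent with the local finiteness of
\[
  \int_0^{r_0}\int\osc_u(x',r)^q\,r^{1-2q}\dd x'\dd r\,.
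\]
By Lemma \ref{LEM:Besov}, this means $u\in W^{\sigma,q}_\loc(\Omega)$. Part (a) is proved.

For (b), let $\Sigma$ be the set of points of $U$ near which $E$ does not have $C^1$ boundary. By Theorem \ref{THEO:Massari} it has the asserted size, and (a) applies in $U\setminus\Sigma$. The last assertion also follows from (a), since for $p>n$ the functions in $W^{\sigma,q}_\loc(\R^{n-1})$ are of class $C^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THEO:partial}]
The claims are local, so we may assume that $E$ has a variational mean curvature $H\in L^p(U)$ in $U$. We use the fact that every $g\in L^1_\loc(U)$ satisfies
\begin{equation}\label{EQ:dens}
  \int_{B_r(x)}|g|\dd y=o(r^s)\quad\text{as }r\searrow0\qquad\text{for }\mathcal H^s\text{-a.e.\ }x\in U\,;
\end{equation}
see \cite[Section 2.4.3]{EG92}.

\smallskip

\emph{Step 1: Flatness at almost every point.} We choose $\tilde p$ with $n-s<\tilde p<\min\{p,8\}$. Then $\tilde p>1$, and by Theorem \ref{THEO:local} the function
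\[
  g(y):=\int_0^1\beta_E(y,t)^{\tilde p+1}t^{-\tilde p-1}\dd t
\]
is locally integrable in $U$. Let $x$ be a point at which \eqref{EQ:dens} holds for both $g$ and $|H|^p$. By \eqref{EQ:mono}, we have $\beta_E(x,r)\le3^n\beta_E(y,t)$ for $y\in B_r(x)$ and $t\in(2r,3r)$. Hence
\[
  r^{n-\tilde p}\beta_E(x,r)^{\tilde p+1}\le C(n,\tilde p)\int_{B_r(x)}g\dd y=o(r^s)\,.
\]
As $s>n-\tilde p$, this shows $\beta_E(x,r)\to0$ as $r\searrow0$.

\smallskip

\emph{Step 2: The rate of decay.} Lemma \ref{LEM:approx} with $W=B_{8r}(x)$ gives $|E\sd F_\lambda|\le C\lambda^{-p}\int_W|H|^p\dd y$. We insert this into \eqref{EQ:sup}, which applies for small $r$ by Step 1, and optimize in $\lambda$. The result is
\[
  \beta_E(x,\theta r)\le C\theta^\gamma\beta_E(x,8r)+C\theta^{-n}\bigg(r^{p-n}\int_{B_{8r}(x)}|H|^p\dd y\bigg)^{1/q}\,.
\]
For fixed $\theta$, the last term is $o(r^\alpha)$. Since $\alpha<\frac pq<\gamma$, we can fix $\theta$ so small that the function $\psi(r):=r^{-\alpha}\beta_E(x,r)$ satisfies $\psi(\theta r)\le\frac12\psi(8r)+o(1)$ as $r\searrow0$. Iteration shows first that $\psi$ is bounded near $0$, and then that $\psi(r)\to0$.

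\smallskip

\emph{Step 3: The tangent half-space.} Assume in addition $x\in\partial^\mathrm{e}E$. Let $r_k:=2^{-k}$, and let $\Pi_k$ be optimal in $B_{r_k}(x)$. By Step 2, $|(\Pi_k\sd\Pi_{k+1})\cap B_{r_{k+1}}(x)|=o(r_k^{n+\alpha})$. We call $k$ central if $|\ell_k(x)|\le\frac12r_k$. If $k+1$ is central and large, then Lemma \ref{LEM:half}(b) gives
\begin{equation}\label{EQ:cauchy}
  |\ell_k(x)-\ell_{k+1}(x)|+r_k|\D\ell_k-\D\ell_{k+1}|=o(r_k^{1+\alpha})\,,
\end{equation}
and in particular $k$ is central. So either all large $k$ are central, or no large $k$ is.

In the second case, the volume fraction of $E$ in $B_{r_k/2}(x)$ is within $o(1)$ of $0$ or of $1$. For large consecutive $k$ the same alternative must occur. Then $E$ has density $0$ or $1$ at $x$, which we have excluded. Hence \eqref{EQ:cauchy} holds for all large $k$. The functions $\ell_k$ then converge to some $\ell_x$ with $\ell_x(x)=0$, and $|\ell_k-\ell_x|=o(r_k^{1+\alpha})$ on $B_{r_k}(x)$. Now \eqref{EQ:rate} follows from Lemma \ref{LEM:half}(a).

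\smallskip

\emph{Step 4: Covering by hypersurfaces.} The points with \eqref{EQ:rate} form the union of the sets
\[
  K_j:=\big\{x\text{ with \eqref{EQ:rate}}\,:\,|(E\sd\Pi_x)\cap B_r(x)|\le r^{n+\alpha}\text{ for all }r\le\tfrac1j\big\}\,,\qquad j\in\mathbb N\,.
\]
If $x,y\in K_j$ and $r:=|x-y|$ is small enough in terms of $j$, then $|(\Pi_x\sd\Pi_y)\cap B_r(x)|\le Cr^{n+\alpha}$. Lemma \ref{LEM:half}(b) yields
\[
  |\D\ell_y\cdot(x-y)|\le C|x-y|^{1+\alpha}\qquad\text{and}\qquad|\D\ell_x-\D\ell_y|\le C|x-y|^\alpha\,.
\]
We split $K_j$ into countably many pieces of small diameter. For each piece, Whitney's extension theorem \cite[Chapter VI]{Ste70} provides $f\in C^{1,\alpha}(\R^n)$ with $f(x)=0$ and $\D f(x)=\D\ell_x$ at all its points. The piece thus lies in $\{f=0,\,\D f\ne0\}$, which is a $C^{1,\alpha}$ hypersurface.
\end{proof}

\begin{rem}[optimality of the exponents]\label{REM:sharp}
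Consider $u(x'):=\sum_{k\ge1}c_k\cos(2^kx_1)$ with $\sum_k2^k|c_k|<\infty$. By the Littlewood--Paley description of Besov spaces \cite{Tri92}, we have $u\in W^{\sigma,q}_\loc(\R^{n-1})$ if and only if $(2^{k\sigma}c_k)_k\in\ell^q$.
\begin{enumerate}[label=\roman*)]
\item For $c_k=2^{-k\sigma}$, the function $u$ is of class $C^{1,\alpha}$ with $\alpha=\frac{p-1}{p+1}$, that is, $p=\frac{1+\alpha}{1-\alpha}$. But it is not in $W^{\sigma,q}_\loc$. By Theorem \ref{THEO:exact}, a domain whose boundary contains more than a full period of the graph has no variational mean curvature in $L^p$. This completes situation \ref{IT:A}.
\item For $c_k=k^{-1}2^{-k\sigma}$, the subgraph of $u$ satisfies \ref{IT:H}. Suppose that \eqref{EQ:rate} held at one boundary point $x$ with some $\alpha\in\big(\frac{p-1}{p+1},1\big)$. Then the Taylor polynomial $a$ of $u$ at $x'$ would satisfy $\int_{B'_r(x')}|u-a|\dd y'\le C(u,x)r^{n+\alpha}$ for all $r>0$. We test $u-a$ with $2^{k(n-1)}\chi(2^k(\,\cdot\,-x'))$, where $\chi$ is a Schwartz function whose Fourier transform is supported near $e_1$ and does not vanish at $e_1$. This gives $c_k=O(2^{-k(1+\alpha)})$, which is false. Hence the exponent in \eqref{EQ:rate} cannot be improved for $s=n-1$.
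\end{enumerate}
\end{rem}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{AP99}
{\sc L.~Ambrosio and E.~Paolini}, Partial regularity for quasi minimizers of perimeter, {\it Ric. Mat.} {\bf48} (1999), supplement, 167--186.

\bibitem{Bar94}
{\sc E.~Barozzi}, The curvature of a set with finite area, {\it Rend. Lincei, Mat. Appl.} {\bf5} (1994), 149--159.

\bibitem{BGT87}
{\sc E.~Barozzi, E.~Gonzalez, and I.~Tamanini}, The mean curvature of a set of finite perimeter, {\it Proc. Am. Math. Soc.} {\bf99} (1987), 313--316.

\bibitem{BK12}
{\sc S.~Blatt and S.~Kolasi\'nski}, Sharp boundedness and regularizing effects of the integral Menger curvature for submanifolds, {\it Adv. Math.} {\bf230} (2012), 839--852.

\bibitem{BDG69}
{\sc E.~Bombieri, E.~De~Giorgi, and E.~Giusti}, Minimal cones and the Bernstein problem, {\it Invent. Math.} {\bf7} (1969), 243--268.

\bibitem{CDPP17}
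{\sc A.~Chambolle, V.~Duval, G.~Peyr\'e, and C.~Poon}, Geometric properties of solutions to the total variation denoising problem, {\it Inverse Probl.} {\bf33} (2017), 015002.

\bibitem{CE05}
{\sc T.~Chan and S.~Esedo\=glu}, Aspects of total variation regularized $L^1$ function approximation, {\it SIAM J. Appl. Math.} {\bf65} (2005), 1817--1837.

\bibitem{CN13}
{\sc J.~Cheeger and A.~Naber}, Quantitative stratification and the regularity of harmonic maps and minimal currents, {\it Commun. Pure Appl. Math.} {\bf66} (2013), 965--990.

\bibitem{CDDD03}
{\sc A.~Cohen, W.~Dahmen, I.~Daubechies, and R.~DeVore}, Harmonic analysis of the space BV, {\it Rev. Mat. Iberoam.} {\bf19} (2003), 235--263.

\bibitem{DS93}
{\sc G.~David and S.~Semmes}, {\it Analysis of and on Uniformly Rectifiable Sets}, American Mathematical Society, 1993.

\bibitem{Dor85}
{\sc J.~Dorronsoro}, Mean oscillation and Besov spaces, {\it Can. Math. Bull.} {\bf28} (1985), 474--480.

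\bibitem{DAG09}
{\sc V.~Duval, J.-F.~Aujol, and Y.~Gousseau}, The TVL1 model: a geometric point of view, {\it Multiscale Model. Simul.} {\bf8} (2009), 154--189.

\bibitem{EG92}
{\sc L.~Evans and R.~Gariepy}, {\it Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{FTV25}
{\sc I.~Fleschler, X.~Tolsa, and M.~Villa}, Carleson's $\varepsilon^2$ conjecture in higher dimensions, {\it Invent. Math.} (2025).

\bibitem{GT01}
{\sc D.~Gilbarg and N.~Trudinger}, {\it Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GM94}
{\sc E.~Gonzalez and U.~Massari}, Variational mean curvatures, {\it Rend. Sem. Mat. Univ. Pol. Torino} {\bf52} (1994), 1--28.

\bibitem{GMT93}
{\sc E.~Gonzalez, U.~Massari, and I.~Tamanini}, Boundaries of prescribed mean curvature, {\it Rend. Lincei, Mat. Appl.} {\bf4} (1993), 197--206.

\bibitem{IM21}
{\sc J.~Iglesias and G.~Mercier}, Convergence of level sets in total variation denoising through variational curvatures in unbounded domains, {\it SIAM J. Math. Anal.} {\bf53} (2021), 1509--1545.

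\bibitem{Jon90}
{\sc P.~Jones}, Rectifiable sets and the traveling salesman problem, {\it Invent. Math.} {\bf102} (1990), 1--15.

\bibitem{Mag12}
{\sc F.~Maggi}, {\it Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{Mas74}
{\sc U.~Massari}, Esistenza e regolarit\`a delle ipersuperfici di curvatura media assegnata in $\R^n$, {\it Arch. Ration. Mech. Anal.} {\bf55} (1974), 357--382.

\bibitem{Mas75}
{\sc U.~Massari}, Frontiere orientate di curvatura media assegnata in $L^p$, {\it Rend. Sem. Mat. Univ. Padova} {\bf53} (1975), 37--52.

\bibitem{Pao98}
{\sc E.~Paolini}, Regularity for minimal boundaries in $\R^n$ with mean curvature in $L^n$, {\it Manuscr. Math.} {\bf97} (1998), 15--35.

\bibitem{SS23}
{\sc T.~Schmidt and J.~H.~Sch\"utt}, The optimal H\"older exponent in Massari's regularity theorem, {\it Calc. Var. Partial Differ. Equ.} {\bf62} (2023), 23 pages.

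\bibitem{SS24}
{\sc T.~Schmidt and J.~H.~Sch\"utt}, Partial regularity for variational integrals with Morrey-H\"older zero-order terms, and the limit exponent in Massari's regularity theorem, arXiv preprint, October 2024.

\bibitem{SS26}
{\sc T.~Schmidt and J.~H.~Sch\"utt}, Variational mean curvatures for general $\mathrm C^{1,\alpha}$ domains, arXiv:2610.24224 (2026).

\bibitem{Ste70}
{\sc E.~Stein}, {\it Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Tam84}
{\sc I.~Tamanini}, Regularity results for almost minimal oriented hypersurfaces in $\R^n$, {\it Quaderni del Dipartimento di Matematica dell'Universit\`a di Lecce} (1984).

\bibitem{Tri92}
{\sc H.~Triebel}, {\it Theory of Function Spaces II}, Birkh\"auser, 1992.

\end{thebibliography}
\end{document}
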